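\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Counting 3-manifolds by their Heegaard diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $g\geq 2$. We show that the number of closed orientable $3$-manifolds having a genus $g$ Heegaard diagram with at most $n$ crossings is asymptotic to an explicit rational multiple of $(n/\pi)^{6g-6}$. In genus two the multiple is $27/5120$. Almost all of these manifolds are hyperbolic and have a unique minimal diagram.
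\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
The lens space $L(p,q)$ has a genus one Heegaard diagram with $p$ crossings, and it determines $q$ up to $q\mapsto \pm q^{\pm1} \pmod p$. Hence the number of manifolds having a genus one diagram with at most $n$ crossings is asymptotic to $3n^2/4\pi^2$. In higher genus there is no such classification, and one splitting has infinitely many diagrams. Han, Yang and Zou \cite{HYZ} ordered splittings by Teichm\"uller distance and determined their number up to a bounded factor. As far as we know, no asymptotic formula has been available for any $g\geq2$, in that ordering or by number of crossings. We give one in both orderings.

Let $S$ be a closed oriented surface of genus $g\geq 2$, let $\Gamma$ be its mapping class group, and put $h=6g-6$. A \emph{cut system} is an isotopy class of $g$ disjoint simple closed curves with connected complement. A \emph{Heegaard diagram} is a pair $(a,b)$ of cut systems, and its number of crossings is the geometric intersection number $i(a,b)$. Attaching handlebodies to the two sides of $S$, so that $a$ bounds discs in one and $b$ in the other, gives a closed orientable $3$-manifold. Let $M_g(n)$ be the number of homeomorphism classes of manifolds obtained from diagrams with $i(a,b)\leq n$.

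\begin{introthm}\label{A}
For every $g\geq2$ there is a positive rational number $r_g$ such that, as $n\to\infty$,
\[
M_g(n)\sim \frac{r_g}{\pi^{6g-6}}\,n^{6g-6}.
\]
In genus two,
\[
M_2(n)\sim\frac{27}{5120\,\pi^6}\,n^6 .
\]
\end{introthm}

The proof also describes a typical manifold in this count. Cutting $S$ along a cut system $a$ gives a planar surface with boundary circles $a_1^\pm,\dots,a_g^\pm$. A \emph{slide} replaces one curve $a_j$ by a simple closed curve in this planar surface that separates $a_j^+$ from $a_j^-$. The result is a cut system for the same handlebody. A slide of $a$ or of $b$ \emph{shortens} $(a,b)$ if it lowers $i(a,b)$.

\begin{introthm}\label{B}
All but $o(n^{6g-6})$ of the manifolds $M$ counted by $M_g(n)$ have the following properties.
\begin{enumerate}
\item $M$ is hyperbolic, its Heegaard genus is $g$, and its genus $g$ Heegaard surface is unique up to isotopy.
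\item Up to homeomorphism and interchange of the two cut systems, $M$ has exactly one genus $g$ diagram that no slide shortens.
\end{enumerate}
\end{introthm}

For such an $M$, any sequence of shortening slides, started at any genus $g$ diagram and continued as long as possible, ends at the diagram with fewest crossings.

To state the result for the Teichm\"uller metric $d$, fix a handlebody $V$ with boundary $S$. Let $\calH<\Gamma$ be the group of classes that extend over $V$. Heegaard splittings of genus $g$ correspond to double cosets $\calH\gamma\calH$. Let $Z$ be the center of $\Gamma$, which has order two if $g=2$ and is trivial otherwise. Let $O$ be a point of the Teichm\"uller space $\calT_g$ whose stabilizer in the extended mapping class group is $Z$; almost every point qualifies. Write $\nu$ for the Thurston measure on the space $\MF$ of measured foliations, and set
\[
\theta=\frac{\nu\{\zeta:\ \Ext(\zeta,O)\leq1 \text{ and }\Ext(\zeta,O)\leq \Ext(\zeta,kO)\text{ for all }k\in\calH\}}{\nu\{\zeta:\ \Ext(\zeta,O)\leq1\}} .
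\]

\begin{introthm}\label{C}
We have $\theta>0$ and, as $R\to\infty$,
\[
\#\{\calH\gamma\calH:\ d(O,\gamma O)\leq R\}\ \sim\ \theta^2\,\#\big(\Gamma\cdot O\cap B(O,R)\big).
\]
\end{introthm}

The right hand side is asymptotic to a constant times $e^{hR}$ by \cite{ABEM}.

\subsection{Remarks and the relation to other works}
Dunfield and Thurston \cite{DT} introduced random Heegaard splittings given by random walks on $\Gamma$, and Maher \cite{Mah} proved that they are hyperbolic with probability tending to one. Lustig and Moriah \cite{LM} showed that large Hempel distance is generic for the Lebesgue measure on $\PMF$. These results weigh gluing maps or curves, rather than manifolds. The closest earlier work is \cite{HYZ}. There the number of double cosets in Theorem \ref{C} is shown to be comparable to $e^{hR}$, and hyperbolic manifolds are shown to be exponentially generic in that ordering. Theorem \ref{C} replaces comparability by an asymptotic formula. We do not obtain error terms.

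Counting \emph{diagrams} is a known problem. A filling diagram is a square-tiled surface with prescribed horizontal and vertical multicurves, and these were counted by Arana-Herrera \cite{AH20} and by Delecroix, Goujard, Zograf and Zorich \cite{DGZZ}, building on Mirzakhani \cite{Mir}. The difficulty in Theorem \ref{A} is to divide by the handlebody group on both sides at once. This changes the main term: in genus two, the number of splittings is asymptotically $(3/16)^2$ times the number of diagrams. By contrast, a generic word in a free group is already minimal in its automorphism orbit \cite{KSS}.

Our method comes from Honaryar's count of the conjugates of a pseudo-Anosov map \cite{Hon}. He assigns to each measured foliation the nearest member of a family of points, with nearness measured by extremal length. He proves that ties have measure zero, approximates distances by quantities defined at infinity, and counts in each cell using \cite{ABEM}. We run this scheme at both ends of a geodesic and for two families, an orbit of $\calH$ and the cut systems of $V$. Miyachi \cite{Miy} has recently shown that the cells of an orbit give fundamental domains on the dissipative part of $\PMF$ for arbitrary subgroups. Proposition \ref{rankone} is a qualitative form of the tracking principle of Arana-Herrera \cite{AH2}.

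\subsection{The outline of the proof}
The Teichm\"uller geodesic from $O$ to $\gamma O$ determines two foliations $\zeta^+$ and $\zeta^-$, one at each end. For most $\gamma$,
\[
i(x,\gamma y)\approx e^{d(O,\gamma O)}\,i(x,\zeta^+)\,i(y,\zeta^-).
\]
The limit set of $\calH$ has measure zero, and this makes the relative error small for all meridians $x,y$ simultaneously. Minimizing over diagrams of a splitting therefore separates into two independent problems, one for $\zeta^+$ and one for $\zeta^-$. Each is a nearest point problem in $\MF$.

Section \ref{cells} shows that these problems have unique solutions almost everywhere, and computes the volumes of their cells. Section \ref{compare} proves the approximation above. It also shows that a diagram with $n$ crossings comes from some $\gamma$ with $e^{d(O,\gamma O)}=O(n)$, so that no mass is lost in the limit. In Section \ref{proofs} we count double cosets. The theorem of Scharlemann and Tomova then shows that almost every manifold has been counted exactly four times.

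\subsection{A formula for the constant}\label{formula}
Consider the ideal triangulations $\Delta$ of a sphere with $2g$ punctures labeled $1^\pm,\dots,g^\pm$, up to orientation-preserving homeomorphisms that fix each puncture. There are finitely many, and each has $6g-6$ edges. Let $Q_\Delta$ be the set of positive edge weights $x$ for which $j^+$ and $j^-$ have the same weighted degree $m_j$ for every $j$, and $m_1+\dots+m_g\leq1$. Let $Q^*_\Delta\subset Q_\Delta$ be defined by the \emph{cut inequalities}: if a set of punctures contains $j^+$ but not $j^-$, then the edges leaving it have total weight at least $m_j$. The degree equations define a subspace of dimension $5g-6$. Let $dx$ be Lebesgue measure on it, normalized by its integer lattice. Define
\[
v_g=\frac{|Z|}{2^g g!}\sum_\Delta\int_{Q_\Delta}m_1\cdots m_g\,dx,
\qquad
v^*_g=\frac{|Z|}{2^g g!}\sum_\Delta\int_{Q^*_\Delta}m_1\cdots m_g\,dx .
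\]
Finally, let $\rho_g$ be Mirzakhani's density of cut systems among all integral multicurves (Theorem \ref{mirz}).

\begin{introthm}\label{D}
As $n\to\infty$,
\[
M_g(n)\sim\frac{\rho_g\,(v_g^*)^2}{4\,v_g}\,n^{6g-6}.
\]
\end{introthm}

\subsection*{Notation}
We write $P\asymp Q$ if $P/Q$ is bounded above and below by positive constants that depend only on the objects fixed in Section \ref{background}. The letter $C$ denotes such a constant, and may change from line to line. The class of $\zeta\neq0$ in $\PMF$ is $[\zeta]$. The extended mapping class group is $\Gamma^\pm$.

\section{Background}\label{background}

\subsection*{Extremal length}
Fix $O$ as in the introduction. Put $\|\zeta\|_X=\Ext(\zeta,X)^{1/2}$ and $\|\zeta\|=\|\zeta\|_O$. For $f\in\Gamma^\pm$, put $|f|=e^{d(O,fO)}$. The sets $\{f:|f|\leq T\}$ are finite. By \cite{GM} and Kerckhoff's formula \cite{Ker80},
\begin{equation}\label{dual}
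\|\zeta\|_X=\max_{\|x\|_X=1}i(x,\zeta),\qquad
|f|=|f^{-1}|=\max_{\|y\|=1}\|fy\|=\max_{\|x\|=\|y\|=1}i(x,fy).
\end{equation}
The measure $\nu$ is normalized as the limit of $n^{-h}\sum\delta_{b/n}$ over all integral multicurves $b$. It is $\Gamma^\pm$-invariant and homogeneous of degree $h$. On the unit sphere $\Sph=\{\|\zeta\|=1\}$ define $\nu_O(E)=\nu\{t\zeta:\zeta\in E,\ 0\leq t\leq 1\}$. We call $\zeta\ne0$ \emph{uniquely ergodic} if $i(\zeta,x)=0$ only for multiples $x$ of $\zeta$. Almost every $\zeta$ has this property \cite{Mas82,Vee}.

\subsection*{Counting theorems}
For $\gamma\in\Gamma\setminus Z$, let $\zeta^+_\gamma\in\Sph$ and $\eta_\gamma\in\Sph$ be the vertical and horizontal foliations of the unit quadratic differential at $O$ that points to $\gamma O$. Put $\zeta^-_\gamma=\zeta^+_{\gamma^{-1}}$. By Teichm\"uller's theorem,
\begin{equation}\label{teich}
i(\zeta^+_\gamma,\eta_\gamma)=1,\qquad
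\|\zeta^+_\gamma\|_{\gamma O}=|\gamma|^{-1},\qquad
\zeta^-_\gamma=|\gamma|^{-1}\,\gamma^{-1}\eta_\gamma .
\end{equation}
We use the bisector count of Athreya, Bufetov, Eskin and Mirzakhani, of which \cite{AH1} gives an effective version.

\begin{theorem}[\cite{ABEM,AH1}]\label{bisector}
There is $c>0$ such that, weakly on $\Sph\times\Sph$ as $T\to\infty$,
\[
T^{-h}\sum_{\gamma\in\Gamma,\ 1<|\gamma|\leq T}\delta_{(\zeta_\gamma^+,\zeta_\gamma^-)}\longrightarrow c\;\nu_O\otimes\nu_O .
\]
\end{theorem}

\begin{theorem}[\cite{Mir}]\label{mirz}
There is a positive number $\rho_g\in\pi^{-h}\,\mathbb Q$ such that the measures $n^{-h}\sum\delta_{b/n}$, summed over all cut systems $b$, converge to $\rho_g\nu$ on compact subsets of $\MF$.
\end{theorem}

\subsection*{Handlebodies}
A \emph{meridian} is an essential curve that bounds a disc in $V$. Fix a cut system $\alpha$ made of meridians, and let $A$ be its stabilizer in $\Gamma$. Then $Z<A<\calH$. The group $\Gamma$ is transitive on cut systems, and $\calH\alpha$ is the set of cut systems made of meridians. Let $\calH^\pm<\Gamma^\pm$ be the group of classes that extend over $V$; it contains $\calH$ with index two. Let $\calL\subset\MF$ be the closure of the set of positive multiples of meridians. It is $\calH^\pm$-invariant.

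\begin{theorem}[Kerckhoff \cite{Ker90}; see also Gadre's appendix to \cite{LM}]\label{limitset}
$\nu(\calL)=0$.
\end{theorem}

Since $\calH$ contains pseudo-Anosov classes \cite{FL}, we can fix a finite set $\Sigma$ of meridians that fills $S$. By compactness of $\Sph$,
\begin{equation}\label{norms}
\|x\|\asymp\sum_{s\in\Sigma}i(s,x),\qquad
|f|\asymp\sum_{s\in\Sigma}\|fs\|\asymp\sum_{s,s'\in\Sigma}i(s,fs').
\end{equation}
For the upper bound on $|f|$, note that $\|f^{-1}x\|\leq C\sum_s i(fs,x)\leq C\|x\|\sum_s\|fs\|$. The lower bound is immediate from \eqref{dual}.

\subsection*{Heegaard splittings}
Sending $\gamma$ to $(\alpha,\gamma\alpha)$ identifies $A\backslash\Gamma/A$ with the set of diagrams modulo $\Gamma$. The manifold $M_\gamma$ given by this diagram depends only on $\calH\gamma\calH$, and we call this double coset a \emph{splitting}. For $H=A$ or $H=\calH$, define
\[
c_H(\gamma)=\min_{a,b\in H\alpha}i(a,\gamma b),\qquad
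F_H(\zeta)=\inf_{a\in H\alpha}i(a,\zeta).
\]
The first function depends only on $H\gamma H$. The second is $H$-invariant and homogeneous of degree one, and $F_\calH$ is also $\calH^\pm$-invariant. The number $M_g(n)$ counts the manifolds $M_\gamma$ with $c_\calH(\gamma)\leq n$.

Inversion, and conjugation by an element of $\calH^\pm\setminus\calH$, generate an action of the Klein four-group on splittings. This action preserves $c_\calH$. Two splittings lie in the same orbit exactly when some homeomorphism between their manifolds matches the Heegaard surfaces. Indeed, such a homeomorphism may or may not exchange the handlebodies, and may or may not reverse the orientation of $S$.

The \emph{Hempel distance} of $\calH\gamma\calH$ is the distance in the curve graph between the set of meridians and its image under $\gamma$.

\begin{theorem}[\cite{Hem,ST}]\label{unique}
If the Hempel distance exceeds $2g$, then $M_\gamma$ is hyperbolic, its Heegaard genus is $g$, and all its genus $g$ Heegaard surfaces are isotopic.
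\end{theorem}

Hyperbolicity follows from \cite{Hem} and the geometrization theorem. The other two assertions are due to Scharlemann and Tomova.

\section{Ties are negligible}\label{cells}

\subsection{Equidistant sets}
We need two statements, one for each family. The first is Honaryar's.

\begin{proposition}[{\cite[Proposition 3.1]{Hon}}]\label{tie1}
If $X\neq Y$ in $\calT_g$, then $\nu\{\zeta:\|\zeta\|_X=\|\zeta\|_Y\}=0$.
\end{proposition}

\begin{proposition}\label{tie2}
If $a\neq a'$ are cut systems, then $\nu\{\zeta: i(a,\zeta)=i(a',\zeta)\}=0$.
\end{proposition}

\begin{proof}
Both functions are piecewise linear in train track charts. If they agree on a set of positive measure, they therefore agree on a nonempty open cone $U$. Choose a pseudo-Anosov class $\varphi$ whose attracting foliation lies in $U$. Choose finitely many curves $y_k$ whose intersection numbers determine a measured foliation \cite{FLP}. For large $N$, every $\varphi^Ny_k$ lies in $U$. Then $i(\varphi^{-N}a,y_k)=i(\varphi^{-N}a',y_k)$ for all $k$, so $a=a'$.
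\end{proof}

Let $\Omega$ be the set of uniquely ergodic $\zeta\notin\calL$ such that
\begin{itemize}
\item $\|f\zeta\|\neq\|f'\zeta\|$ for all $f,f'\in\Gamma^\pm$ with $fZ\neq f'Z$;
\item $i(a,\zeta)\neq i(a',\zeta)$ for all cut systems $a\neq a'$.
\end{itemize}
This is an $\calH^\pm$-invariant cone. It has full measure, by Theorem \ref{limitset} and the two propositions.

\subsection{The cells}
The next lemma is a form of Masur's theorem \cite{Mas86} that $\calH$ acts properly discontinuously on the Masur domain.

\begin{lemma}\label{proper}
Every $\zeta\in\Omega$ has a neighborhood $U$ and a number $\delta>0$ such that
\[
i(x,\zeta')\geq\delta\|x\|\quad\text{and}\quad\|f\zeta'\|\geq\delta|f|
\qquad\text{for all }\zeta'\in U,\ x\in\calL,\ f\in\calH^\pm .
\]
\end{lemma}

\begin{proof}
Since $\zeta$ is uniquely ergodic and not in $\calL$, the function $i(\cdot,\zeta)$ is positive on the compact set $\calL\cap\Sph$. This gives the first inequality. By \eqref{norms},
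\[
\|f\zeta'\|\asymp\sum_{s\in\Sigma}i(f^{-1}s,\zeta')\geq\delta\sum_{s\in\Sigma}\|f^{-1}s\|\asymp\delta|f| .
\]
Decreasing $\delta$ gives the second.
\end{proof}

For $H=A$ or $H=\calH$, define
\begin{align*}
\calD_H&=\{\zeta:\ \|\zeta\|\leq\|k\zeta\|\text{ for all }k\in H\},\\
\calW&=\{\zeta:\ i(\alpha,\zeta)\leq i(a,\zeta)\text{ for all }a\in\calH\alpha\},\\
V_H&=\nu\big(\calD_H\cap\{F_H\leq1\}\big)=\int_{\calD_H\cap\Sph}F_H^{-h}\,d\nu_O .
\end{align*}
Let $\zeta\in\Omega$. By Lemma \ref{proper}, the function $k\mapsto\|k\zeta\|$ attains its minimum on $H/Z$, and the function $a\mapsto i(a,\zeta)$ takes only finitely many values below any bound on $\calH\alpha$. By the definition of $\Omega$, both minima are attained exactly once. In particular $F_H(\zeta)>0$. Up to null sets, it follows that $\calD_H$ is a fundamental domain for $H/Z$, and that the cells $k\calW$ with $k\in\calH/A$ partition $\MF$. Hence $\nu_O(\calD_H\cap\Sph)>0$ and $V_H>0$.

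The set $\calD_A\cap\calW$ is then a second fundamental domain for $\calH/Z$. On it $F_\calH=i(\alpha,\cdot)$, and so
\begin{equation}\label{volumes}
V_A=\nu\big(\calD_A\cap\{i(\alpha,\cdot)\leq1\}\big),\qquad
V_\calH=\nu\big(\calD_A\cap\calW\cap\{i(\alpha,\cdot)\leq1\}\big).
\end{equation}

\subsection{The volume of a cell}
The following lemma goes back to Whitehead and Zieschang \cite{Zie}. Put an integral multicurve $b$ in minimal position with $a\in\calH\alpha$, and cut along $a$. The arcs of $b$ are the edges of a planar graph with vertices $a_j^\pm$, in which $a_j^\pm$ has degree $m_j=i(a_j,b)$.

\begin{lemma}\label{whitehead}
Suppose that every component of $b$ meets $a$. The following are equivalent.
\begin{enumerate}
\item $i(a,b)\leq i(a',b)$ for all $a'\in\calH\alpha$.
\item No slide of $a$ lowers $i(a,b)$.
\item For every $j$, every set of vertices containing $a_j^+$ but not $a_j^-$ has at least $m_j$ edges leaving it.
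\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (1) implies (2).

Suppose that a set $U$ violates (3). Replace $U$ by the component containing $a_j^+$ of the subgraph induced on $U$. This does not increase the number of edges leaving it. The boundary of a regular neighborhood of this subgraph meets $b$ fewer than $m_j$ times. One of its components separates $a_j^+$ from $a_j^-$, and gives a slide that violates (2).

Now assume (3). Applying it to single vertices and their complements shows that the graph has no loops. So the components of $b$ spell cyclically reduced words in the basis of $\pi_1(V)$ dual to $a$. Their total length is $i(a,b)$, and our graph is their Whitehead graph. Condition (3) says that no Whitehead automorphism lowers the total cyclic length. By Whitehead's theorem \cite[\S I.4]{LS}, no change of basis lowers it. In the basis dual to $a'$ the total cyclic length is at most $i(a',b)$, and (1) follows.
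\end{proof}

\begin{proposition}\label{polytopes}
We have $V_A=v_g$ and $V_\calH=v_g^*$. Both numbers are rational.
\end{proposition}

\begin{proof}
Let $A_0<A$ be the subgroup that preserves each side of each curve of $\alpha$. It has index $2^gg!$. It meets $Z$ trivially, because the hyperelliptic involution exchanges the sides of a nonseparating curve. Thus the volume of an $A$-invariant set modulo $A/Z$ is $|Z|/(2^gg!)$ times its volume modulo $A_0$.

The group $A_0$ is an extension of the pure mapping class group of the $2g$-punctured sphere by the group $\mathbb Z^g$ of twists along $\alpha$. This pure mapping class group acts freely on ideal triangulations, and its orbits are the classes $\Delta$ of Section \ref{formula}.

Almost every measured lamination is minimal and has only ideal triangles as complementary regions. Such a lamination meets $S\setminus\alpha$ in an ideal triangulation with positive weights $x$ that satisfy the degree equations. It is determined by these data and by twist parameters $t\in\mathbb R^g$, and the Dehn twist along $\alpha_j$ adds $m_j$ to $t_j$. Integral multicurves have integral $x$, and for each such $x$ their twist parameters form a translate of $\mathbb Z^g$. Hence $d\nu=dx\,dt$ in these coordinates. Modulo twists, the fiber over $x$ has volume $m_1\cdots m_g$. Since $i(\alpha,\cdot)=\sum m_j$, the first formula in \eqref{volumes} gives $V_A=v_g$.

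In these coordinates $\calW$ is defined by the cut inequalities. Indeed, rational points that satisfy them lie in $\calW$ by Lemma \ref{whitehead}, and $\calW$ is closed. If one of them fails, the slide constructed in that lemma lowers the intersection number. So the second formula in \eqref{volumes} gives $V_\calH=v_g^*$.

Both numbers are integrals of rational polynomials over rational polytopes, so they are rational.
\end{proof}

\begin{lemma}\label{genustwo}
We have $v_2=1/480$, $v_2^*=1/2560$ and $\rho_2=288/\pi^6$.
\end{lemma}

\begin{proof}
Here $|Z|/(2^gg!)=1/4$. Weighted triangulations are dual to metric ribbon graphs. The number of integral metric ribbon graphs of genus zero with perimeters $b_1,\dots,b_4$ of even sum is $\frac14\sum b_k^2+O(1)$, by \cite{Nor}. Taking perimeters $m_1,m_1,m_2,m_2$ gives
\[
v_2=\frac14\int_{m_1+m_2\leq1}\frac{m_1^2+m_2^2}{2}\,m_1m_2\,dm_1\,dm_2=\frac14\cdot\frac1{120},
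\]
where $m_1,m_2\geq0$ throughout.

The cut inequalities exclude loops. In a triangulation without loops, the degree equations force the same total weight $y$ on the pairs $1^+2^+$ and $1^-2^-$. They also force the same total weight $z$ on $1^+2^-$ and $1^-2^+$. The pair $j^+j^-$ then has total weight $m_j-y-z$. The sets $\{1^+,2^+\}$ and $\{1^+,2^-\}$ are left by edges of total weight $m_1+m_2-2y$ and $m_1+m_2-2z$. So the cut inequalities read
\[
y,\,z\leq\tfrac12\min(m_1,m_2).
\]

A triangulation without loops is either a tetrahedron, or has a double edge joining two punctures and no edge joining the other two. If the double edge joins a puncture $1^\pm$ to a puncture $2^\pm$, the degree equations have no positive solution. If it joins $j^+$ to $j^-$, then $y+z=\min(m_1,m_2)$, and the cut inequalities force $y=z$, a null set.

There remain the two labeled tetrahedra. On each, $(m_1,m_2,y,z)$ are unimodular coordinates, and the cut inequalities define a square in $(y,z)$. Hence
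\begin{align*}
v_2^*&=\frac14\cdot2\int_{m_1+m_2\leq1}\frac{\min(m_1,m_2)^2}{4}\,m_1m_2\,dm_1\,dm_2\\
&=\frac14\int_0^{1/2}\frac{u^3(1-2u)}{2}\,du=\frac14\cdot\frac1{640}.
\end{align*}

The density of a type of multicurve is its share of the Masur--Veech volume \cite{DGZZ}. In genus two that paper gives the total volume $\pi^6/15$. Cut systems with arbitrary positive integer weights contribute
\[
\frac{8\pi^6}{225}=\frac{96}5\sum_{k,l\geq1}\frac1{k^2l^4},
\]
and the term $k=l=1$ is the contribution of the cut systems themselves. Thus $\rho_2=(96/5)/(\pi^6/15)=288/\pi^6$.
\end{proof}

\section{Comparing distance and crossing number}\label{compare}

\subsection{Short representatives}

\begin{lemma}\label{short}
Every diagram $(a,b)$ is $\Gamma$-equivalent to a diagram $(\alpha,\gamma\alpha)$ with $|\gamma|\leq C\,(i(a,b)+1)$.
\end{lemma}

\begin{proof}
Draw $a$ and $b$ with $n=i(a,b)$ transverse crossings, and put a vertex on each curve that has no crossing. The graph $a\cup b$ has at most $2g$ components, so the first homology of its complement has rank at most $4g$. Adding at most $4g$ arcs, we obtain a graph $G\supset a\cup b$ whose faces are discs. We can arrange that $G$ has valence at most four and at most $n+10g$ vertices.

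Since $S\setminus a$ is connected, the dual graph of $G$ has a spanning tree that crosses no edge of $a$. Delete from $G$ the edges crossed by this tree, and then repeatedly delete vertices of valence one. The result is a graph $G_a$ with $a\subset G_a\subset G$, whose complement is a single disc. It has Euler characteristic $1-2g$, so it has at most $6g-3$ edges once vertices of valence two are ignored. There are thus finitely many triples $(S,G_a,a)$ up to orientation-preserving homeomorphism.

Fix a model $(S,G',\alpha)$ for each of them, and homotope every curve of $\Sigma$ to a closed edge path in $G'$. It follows that there is $\varphi\in\Gamma$ with $\varphi\alpha=a$ such that each $\varphi s$, for $s\in\Sigma$, is homotopic to a closed edge path in $G$ that runs over every edge at most $C$ times. In the same way we find $\psi\in\Gamma$ with $\psi\alpha=b$ and the same property.

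Two such paths can be perturbed so that they are disjoint along the edges of $G$ and cross at most $4C^2$ times near each vertex. Hence $\sum_{s,s'} i(\varphi s,\psi s')\leq C(n+1)$. By \eqref{norms}, the class $\gamma=\varphi^{-1}\psi$ is as required.
\end{proof}

\subsection{Approximation at infinity}
We say that a sequence $\gamma_j\in\Gamma$ \emph{converges to} $(\zeta^+,\zeta^-)\in\Sph\times\Sph$ if $|\gamma_j|\to\infty$ and $\zeta^\pm_{\gamma_j}\to\zeta^\pm$. The next proposition plays the role of the Busemann approximation in \cite{Hon}.

\begin{proposition}\label{rankone}
Suppose that $\gamma_j$ converges to $(\zeta^+,\zeta^-)$ and that $\zeta^+$ is uniquely ergodic. If $y_j\to y$ in $\MF$, then $\gamma_jy_j/|\gamma_j|\to i(y,\zeta^-)\,\zeta^+$. Consequently, uniformly for $x$ and $y$ in compact sets,
\begin{equation}\label{kernel}
\frac{i(x,\gamma_jy)}{|\gamma_j|}\longrightarrow i(x,\zeta^+)\,i(y,\zeta^-).
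\end{equation}
\end{proposition}

\begin{proof}
The foliations $z_j=\gamma_jy_j/|\gamma_j|$ are bounded, by \eqref{dual}. Pass to any subsequence along which $z_j\to z$ and $\eta_{\gamma_j}\to\eta$. By \eqref{dual} and \eqref{teich},
\[
i(z_j,\zeta^+_{\gamma_j})\leq\|z_j\|_{\gamma_jO}\,\|\zeta^+_{\gamma_j}\|_{\gamma_jO}=\frac{\|y_j\|}{|\gamma_j|^{2}}\longrightarrow0 .
\]
So $z=t\zeta^+$ for some $t\geq0$. By \eqref{teich} again, $i(\zeta^+,\eta)=1$ and $i(z_j,\eta_{\gamma_j})=i(y_j,\zeta^-_{\gamma_j})$. Therefore $t=i(z,\eta)=i(y,\zeta^-)$.
\end{proof}

\begin{corollary}\label{uniform}
Suppose that $\gamma_j$ converges to $(\zeta^+,\zeta^-)$, with $\zeta^\pm\in\Omega$.
\begin{enumerate}
\item Uniformly over all meridians $x,y$, and hence over all $x,y\in\calH\alpha$,
\[
i(x,\gamma_jy)=(1+o(1))\,|\gamma_j|\,i(x,\zeta^+)\,i(y,\zeta^-).
\]
\item There is a finite set $K\subset\calH^\pm$ such that, for large $j$, all $f,f'\in\calH^\pm$ with $|f\gamma_jf'|\leq|\gamma_j|$ lie in $K$.
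\item For fixed $f,f'\in\Gamma^\pm$, we have $|f\gamma_jf'|/|\gamma_j|\to\|f\zeta^+\|\,\|f'^{-1}\zeta^-\|$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{proper}, the limit in \eqref{kernel} is bounded below by a positive number for $x,y\in\calL\cap\Sph$. This gives (1) for meridians, by homogeneity. For cut systems, sum over components.

By \eqref{norms}, part (1) and Lemma \ref{proper}, there is $\delta>0$ such that, for large $j$ and all $f,f'\in\calH^\pm$,
\[
|f\gamma_jf'|\asymp\sum_{s,s'\in\Sigma}i(f^{-1}s,\gamma_jf's')
\geq\delta|\gamma_j|\sum_{s}\|f^{-1}s\|\sum_{s'}\|f's'\|\asymp\delta|\gamma_j|\,|f|\,|f'| .
\]
This gives (2). For (3), use \eqref{dual} to write $|f\gamma_jf'|$ as the maximum of $i(f^{-1}x,\gamma_jf'y)$ over $x,y\in\Sph$, and apply \eqref{kernel}.
\end{proof}

\begin{definition}
A splitting $\calH\gamma\calH$ is \emph{regular} if
\begin{itemize}
\item[(R1)] its Hempel distance exceeds $2g$;
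\item[(R2)] its orbit under the Klein four-group has four elements;
\item[(R3)] there is exactly one pair $a,b\in\calH\alpha$ such that no slide shortens $(a,\gamma b)$.
\end{itemize}
\end{definition}

Regularity is preserved by the four-group. We call an element of a double coset \emph{shortest} if it minimizes $|\cdot|$ on that double coset.

\begin{proposition}\label{generic}
Let $H=A$ or $H=\calH$. Suppose that $\gamma_j$ converges to $(\zeta^+,\zeta^-)$, where $\zeta^\pm\in\Omega$ and $[\zeta^-]\notin\calH^\pm[\zeta^+]$.
\begin{enumerate}
\item If $\zeta^+$ and $\zeta^-$ both lie in $\calD_H$, then for large $j$ the shortest elements of $H\gamma_jH$ are exactly those of $Z\gamma_j$. Otherwise, $\gamma_j$ is not shortest for large $j$.
\item $c_H(\gamma_j)/|\gamma_j|\to F_H(\zeta^+)F_H(\zeta^-)$.
\item The splitting $\calH\gamma_j\calH$ is regular for large $j$.
\end{enumerate}
\end{proposition}

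\begin{proof}
For (1), Corollary \ref{uniform}(2) leaves only finitely many competitors $k\gamma_jk'$, with $k,k'\in H\cap K$. Suppose that $\zeta^\pm\in\calD_H$. By the definition of $\Omega$, we have $\|k\zeta^+\|\,\|k'^{-1}\zeta^-\|>1$ unless $k,k'\in Z$, and Corollary \ref{uniform}(3) gives the claim. If one of $\zeta^\pm$ is not in $\calD_H$, then this product is less than one for some $k,k'\in H$, and the same corollary applies.

Part (2) is immediate from Corollary \ref{uniform}(1). We prove (3) one condition at a time.

\emph{Condition (R1).} We use the limiting argument of Kobayashi and Luo (see \cite{Hem}). If (R1) fails along a subsequence, there are curves $e^j_0,\dots,e^j_{2g}$, consecutive ones having intersection number zero, such that $e_0^j$ and $y_j=\gamma_j^{-1}e^j_{2g}$ are meridians. After passing to a subsequence, $y_j/\|y_j\|$ converges to a point of $\calL\cap\Sph$, which has positive intersection with $\zeta^-$. Proposition \ref{rankone} then gives $[e^j_{2g}]\to[\zeta^+]$. Since $\zeta^+$ is uniquely ergodic, downward induction gives $[e^j_k]\to[\zeta^+]$ for every $k$. For $k=0$ this contradicts $\zeta^+\notin\calL$.

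\emph{Condition (R2).} If (R2) fails, there are $f,f'\in\calH^\pm$ such that either $f\gamma_jf'=\gamma_j^{-1}$, or $f\gamma_jf'=\gamma_j$ with $f$ reversing orientation. In both cases $|f\gamma_jf'|=|\gamma_j|$. By Corollary \ref{uniform}(2), we may pass to a subsequence on which $f$, $f'$ and the case are constant. By \eqref{kernel},
\[
\frac{i(x,f\gamma_jf'y)}{|\gamma_j|}\to i(x,f\zeta^+)\,i(y,f'^{-1}\zeta^-),\qquad
\frac{i(x,\gamma_j^{-1}y)}{|\gamma_j|}\to i(x,\zeta^-)\,i(y,\zeta^+).
\]
In the first case we get $[f\zeta^+]=[\zeta^-]$, which was excluded. In the second case we get $f\zeta^+=t\zeta^+$ for some $t>0$. Since $F_\calH$ is $f$-invariant and positive at $\zeta^+$, we have $t=1$. Then $\|f\zeta^+\|=\|\zeta^+\|$ with $f\notin Z$, which contradicts $\zeta^+\in\Omega$.

\emph{Condition (R3).} A pair with the fewest crossings cannot be shortened, so we need only prove uniqueness. Let $a^\pm\in\calH\alpha$ be the unique minimizers of $i(\cdot,\zeta^\pm)$. These functions take finitely many values below any bound. So there is $\epsilon>0$ with $i(a,\zeta^\pm)\geq(1+\epsilon)\,i(a^\pm,\zeta^\pm)$ for all $a\neq a^\pm$ in $\calH\alpha$. By Corollary \ref{uniform}(1), for large $j$,
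\[
i(a^+,\gamma_jb)<i(a,\gamma_jb)\qquad\text{for all }a,b\in\calH\alpha\text{ with }a\neq a^+ .
\]
By (R1), every component of $\gamma_jb$ meets $a$. Lemma \ref{whitehead} therefore gives a shortening slide whenever $a\neq a^+$. Exchanging the two handlebodies gives one whenever $b\neq a^-$.
\end{proof}

\section{Proofs}\label{proofs}

\subsection{Preliminary discussion}
The following standard lemma turns the statements about sequences in Section \ref{compare} into counts.

\begin{lemma}\label{limit}
Let $Y$ be a compact metric space and let $P_n$ be finite sets. Let $x_n\colon P_n\to Y$ and $w_n\colon P_n\to[0,1]$ be maps, and let $w\colon Y\to[0,1]$ be measurable. Suppose that $n^{-h}\sum_{p\in P_n}\delta_{x_n(p)}$ converges weakly to a finite measure $m$. Suppose also that, for $m$-almost every $y$,
\[
n_j\to\infty,\quad p_j\in P_{n_j},\quad x_{n_j}(p_j)\to y\qquad\Longrightarrow\qquad w_{n_j}(p_j)\to w(y).
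\]
Then $n^{-h}\sum_{p\in P_n}w_n(p)\to\int w\,dm$.
\end{lemma}

\begin{proof}
Let $m'$ be a subsequential limit of the measures $n^{-h}\sum_p\delta_{(x_n(p),w_n(p))}$ on $Y\times[0,1]$. It projects to $m$. Every point $(y,t)$ in its support is a limit of points $(x_{n_j}(p_j),w_{n_j}(p_j))$ with $n_j\to\infty$. Hence $t=w(y)$ almost everywhere for $m'$, and $\int t\,dm'=\int w\,dm$.
\end{proof}

Let $N_H(n)$ be the number of double cosets $H\gamma H$ with $c_H(\gamma)\leq n$. Thus $N_A$ counts diagrams and $N_\calH$ counts splittings. Let $c$ be the constant of Theorem \ref{bisector}.

\begin{theorem}\label{double}
For $H=A$ and for $H=\calH$,
\[
N_H(n)\sim\frac{c}{|Z|}\,V_H^2\,n^h .
\]
Only $o(n^h)$ of the splittings counted by $N_\calH(n)$ are not regular.
\end{theorem}

\begin{proof}
Fix a large number $T$. By Lemma \ref{short}, for $n\geq1$, the shortest elements of every double coset counted by $N_H(n)$ satisfy $|\gamma|\leq Tn$. Put
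\[
P_n=\{\gamma\in\Gamma:1<|\gamma|\leq Tn\},\qquad
x_n(\gamma)=\big(|\gamma|/n,\ \zeta^+_\gamma,\ \zeta^-_\gamma\big)\in[0,T]\times\Sph\times\Sph .
\]
Applying Theorem \ref{bisector} at radius $rn$, for each $r\in(0,T]$, shows that the measures in Lemma \ref{limit} converge to
\[
m=c\,h\,r^{h-1}dr\otimes\nu_O\otimes\nu_O .
\]

If $\gamma$ is shortest in $H\gamma H$ and $c_H(\gamma)\leq n$, let $w_n(\gamma)$ be the reciprocal of the number of shortest elements of $H\gamma H$. Otherwise let $w_n(\gamma)=0$. Then $\sum_{P_n}w_n=N_H(n)-1$, the trivial double coset being omitted. Let $w$ be $1/|Z|$ times the indicator function of
\[
\{(r,\zeta^+,\zeta^-):\ \zeta^\pm\in\calD_H,\ \ rF_H(\zeta^+)F_H(\zeta^-)<1\}.
\]

For $m$-almost every $(r,\zeta^+,\zeta^-)$, we have $r>0$ and $rF_H(\zeta^+)F_H(\zeta^-)\neq1$. Almost every $(\zeta^+,\zeta^-)$ also satisfies the hypotheses of Proposition \ref{generic}, because $\Omega$ has full measure and $\nu_O$ has no atoms. Parts (1) and (2) of that proposition verify the hypothesis of Lemma \ref{limit}. Therefore
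\[
\lim_{n\to\infty}\frac{N_H(n)}{n^h}=\frac c{|Z|}\iint_{(\calD_H\cap\Sph)^2}\min\Big(T,\ \frac1{F_H(\zeta^+)F_H(\zeta^-)}\Big)^h\,d\nu_O\,d\nu_O .
\]
The left hand side does not depend on $T$. Letting $T\to\infty$ gives the value $cV_H^2/|Z|$.

For the last assertion, take $H=\calH$ and set $w_n(\gamma)=0$ whenever $\calH\gamma\calH$ is regular. By Proposition \ref{generic}(3), Lemma \ref{limit} now applies with $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Repeat the proof of Theorem \ref{double} with $H=\calH$, $T=1$ and $n=e^R$, dropping the condition on $c_H$ from $w_n$ and the condition on $r$ from $w$. The number of double cosets in question is then asymptotic to $c\,|Z|^{-1}\nu_O(\calD_\calH\cap\Sph)^2e^{hR}$. By Theorem \ref{bisector}, the number of orbit points in $B(O,R)$ is asymptotic to $c\,|Z|^{-1}\nu_O(\Sph)^2e^{hR}$. The ratio is $\theta^2$, and we saw in Section \ref{cells} that it is positive.
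\end{proof}

\subsection{Concluding the proof}
We identify $c$ by counting diagrams a second time. The resulting count of diagrams is of the kind obtained in \cite{AH20,DGZZ}. We include the argument because it fixes the normalization.

\begin{lemma}\label{calibrate}
We have $N_A(n)\sim\rho_gV_An^h$. Consequently $c/|Z|=\rho_g/V_A$.
\end{lemma}

\begin{proof}
The number $N_A(n)$ counts the $A$-orbits of cut systems $b$ with $i(\alpha,b)\leq n$. Fix a large $T$. By Lemma \ref{short} and \eqref{dual}, the elements of least norm in each such orbit satisfy $\|b\|\leq Tn$.

Let $P_n$ be the set of cut systems with $\|b\|\leq Tn$, and let $x_n(b)=b/n$. By Theorem \ref{mirz}, the limit measure is $\rho_g\nu$ on $\{\|\zeta\|\leq T\}$. If $b$ has least norm in $Ab$ and $i(\alpha,b)\leq n$, let $w_n(b)$ be the reciprocal of the number of elements of least norm in $Ab$. Otherwise let $w_n(b)=0$.

Suppose that $b_j/n_j\to\zeta$, where $\zeta\in\Omega$ and $i(\alpha,\zeta)\neq1$. By Lemma \ref{proper}, for large $j$ the inequality $\|kb_j\|\leq\|b_j\|$ confines $k\in A$ to a fixed finite set. Moreover $\|k\zeta\|\neq\|\zeta\|$ for $k\notin Z$, and $Z$ fixes every cut system. So $w_{n_j}(b_j)$ is eventually $1$ if $\zeta\in\calD_A$ and $i(\alpha,\zeta)<1$, and is eventually $0$ otherwise.

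Apply Lemma \ref{limit}, let $T\to\infty$, and use \eqref{volumes}. This gives the first assertion. Comparing it with Theorem \ref{double} gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By Theorem \ref{double}, Lemma \ref{calibrate} and Proposition \ref{polytopes},
\[
N_\calH(n)\sim\frac{\rho_g\,(v_g^*)^2}{v_g}\,n^h .
\]
The map $\calH\gamma\calH\mapsto M_\gamma$ sends the splittings counted here onto the manifolds counted by $M_g(n)$. The splittings that are not regular account for $o(n^h)$ manifolds.

Let $\calH\gamma\calH$ be regular. By (R1) and Theorem \ref{unique}, every genus $g$ splitting of $M_\gamma$ lies in the four-group orbit of $\calH\gamma\calH$. By (R2) this orbit has four elements. They are all regular and have the same value of $c_\calH$. So the map is exactly four-to-one on regular splittings, and
\[
M_g(n)=\tfrac14N_\calH(n)+o(n^h). \qedhere
\]
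\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The numbers $v_g$, $v_g^*$ and $\pi^h\rho_g$ are positive and rational, by Section \ref{cells} and Theorem \ref{mirz}. The first assertion therefore follows from Theorem \ref{D}. In genus two, Lemma \ref{genustwo} gives
\[
\frac{\rho_2\,(v_2^*)^2}{4\,v_2}=\frac14\cdot\frac{288}{\pi^6}\cdot\frac{480}{2560^2}=\frac{27}{5120\,\pi^6}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Theorem \ref{double}, all but $o(n^h)$ of the manifolds come from a regular splitting $\calH\gamma\calH$. For these, (1) follows from (R1) and Theorem \ref{unique}. By uniqueness of the Heegaard surface, every genus $g$ diagram of $M_\gamma$ is homeomorphic, possibly after interchanging its cut systems, to $(a,\gamma b)$ for some $a,b\in\calH\alpha$. Assertion (2) is then (R3).
\end{proof}

\begin{thebibliography}{DGZZ21}

\bibitem[ABEM12]{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

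\bibitem[AH20a]{AH20} F. Arana-Herrera, \emph{Counting square-tiled surfaces with prescribed real and imaginary foliations and connections to Mirzakhani's asymptotics for simple closed hyperbolic geodesics}, J. Mod. Dyn. 16 (2020).

\bibitem[AH20b]{AH1} F. Arana-Herrera, \emph{Effective mapping class group dynamics I: Counting lattice points in Teichm\"uller space}, arXiv:2010.03123.

\bibitem[AH21]{AH2} F. Arana-Herrera, \emph{Effective mapping class group dynamics II: Geometric intersection numbers}, arXiv:2104.01694.

\bibitem[DGZZ21]{DGZZ} V. Delecroix, \'E. Goujard, P. Zograf and A. Zorich, \emph{Masur--Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves}, Duke Math. J. 170 (2021).

\bibitem[DT06]{DT} N. Dunfield and W. Thurston, \emph{Finite covers of random 3-manifolds}, Invent. Math. 166 (2006).

\bibitem[FL80]{FL} A. Fathi and F. Laudenbach, \emph{Diff\'eomorphismes pseudo-Anosov et d\'ecomposition de Heegaard}, C. R. Acad. Sci. Paris 291 (1980).

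\bibitem[FLP79]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem[GM91]{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[Hem01]{Hem} J. Hempel, \emph{3-manifolds as viewed from the curve complex}, Topology 40 (2001).

\bibitem[Hon21]{Hon} P. Honaryar, \emph{A conjugacy class counting in Teichm\"uller space}, arXiv:2108.03775.

\bibitem[HYZ23]{HYZ} S. Han, W. Yang and Y. Zou, \emph{Counting double cosets with application to generic 3-manifolds}, arXiv preprint (2023).

\bibitem[Ker80]{Ker80} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem[Ker90]{Ker90} S. Kerckhoff, \emph{The measure of the limit set of the handlebody group}, Topology 29 (1990).

\bibitem[KSS06]{KSS} I. Kapovich, P. Schupp and V. Shpilrain, \emph{Generic properties of Whitehead's algorithm and isomorphism rigidity of random one-relator groups}, Pacific J. Math. 223 (2006).

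\bibitem[LM12]{LM} M. Lustig and Y. Moriah, \emph{Are large distance Heegaard splittings generic?}, with an appendix by V. Gadre, J. Reine Angew. Math. 670 (2012).

\bibitem[LS77]{LS} R. Lyndon and P. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Mah10]{Mah} J. Maher, \emph{Random Heegaard splittings}, J. Topol. 3 (2010).

\bibitem[Mas82]{Mas82} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem[Mas86]{Mas86} H. Masur, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem[Mir08]{Mir} M. Mirzakhani, \emph{Growth of the number of simple closed geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008).

\bibitem[Miy26]{Miy} H. Miyachi, \emph{Hopf decomposition of the actions of subgroups of the mapping class group}, arXiv:2609.10175.

\bibitem[Nor10]{Nor} P. Norbury, \emph{Counting lattice points in the moduli space of curves}, Math. Res. Lett. 17 (2010).

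\bibitem[ST06]{ST} M. Scharlemann and M. Tomova, \emph{Alternate Heegaard genus bounds distance}, Geom. Topol. 10 (2006).

\bibitem[Vee82]{Vee} W. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).

\bibitem[Zie65]{Zie} H. Zieschang, \emph{On simple systems of paths on complete pretzels}, Mat. Sb. 66 (1965).

\end{thebibliography}

\end{document}
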